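\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{The Hairer--Quastel universality result\\ for H\"older nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hairer--Quastel universality result for weakly asymmetric stochastic PDEs whose nonlinearity is only locally H\"older continuous of order larger than $1/2$, for example $F(u)=|u|$. The noise is white in time and smooth in space. We need neither a symmetry of $F$ nor an invariant measure, and the result holds on the torus and on the line, for continuous initial heights.
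\end{abstract}

\section{Introduction}

Let $v$ solve the weakly asymmetric equation
\begin{equation}\label{eq:v}
\partial_t v=\Delta v+\eps^{1/2}\partial_xF(v)+\partial_x\chi
\end{equation}
on $[0,\infty)\times\eps^{-1}\D$, where $\D$ is the torus $\mathbb T=\R/2\pi\mathbb Z$ or the line $\R$, and $\chi$ is a Gaussian noise with smooth spatial correlations. Hairer and Quastel~\cite{HQ18} proved that $v$ rescales to the stochastic Burgers equation if $F$ is an even polynomial. Their approach was extended to even $F\in C^{7+}$ by Hairer and Xu~\cite{HX19} and to even $F\in C^{2+}$ by Kong and Zhao~\cite{KZ22}; see~\cite{KWX24} for Poisson noise and other smoothing operators. These results are on the torus and rest on a pathwise second order Taylor expansion of $F$. The case of Lipschitz $F$, and in particular $F(u)=|u|$, is raised as a problem in~\cite[Section~1.3]{HX19}.

To our knowledge, rougher nonlinearities have only been treated after changing the equation so that it has an explicit invariant measure. Gubinelli and Perkowski~\cite{GP16} insert a Fourier projection in front of $F(v)$ and prove convergence in equilibrium, provided $F$ and $F'$ are square integrable for the Gaussian measure. They leave the unmodified equation~\eqref{eq:v} open~\cite[Remark~3]{GP16}. Yang~\cite{Y23} extended their result to non-stationary data. On the line, he derived the KPZ equation from lattice models with product invariant measures and polynomial nonlinearities~\cite{Y25}; see~\cite{Y26} for the half-line.

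Here we treat~\eqref{eq:v} itself, with noise that is white in time as in~\cite{GP16}. Fix $\rho\in C_c^\infty(\R)$ with $\int\rho=1$, and let $\chi$ be the spatial convolution of $\rho$ with a space-time white noise of variance~$2$. Our only assumption on $F$ is that for some $\alpha\in(1/2,1]$ and $C,M\geqslant0$
\begin{equation}\label{eq:holder}
|F(x)-F(y)|\leqslant C|x-y|^\alpha(1+|x|+|y|)^M,\qquad x,y\in\R.
\end{equation}
With a standard normal variable $N$ and the Hermite polynomials $\mathrm{He}_k$ we set
\[
\sigma=\|\rho\|_{L^2},\qquad c_k(F)=\frac1{k!\,\sigma^k}\EE[F(\sigma N)\mathrm{He}_k(N)].
\]
We work with the height function, so that $v=\partial_xh$ and
\begin{equation}\label{eq:h}
\partial_th=\Delta h+\eps^{1/2}F(\partial_xh)+\chi.
\end{equation}
Functions on a torus are viewed as periodic functions on $\R$. Let $W(t)=\int_0^t\chi(s)\dd s$. A \emph{solution} to~\eqref{eq:h} on a compact time interval is a continuous random function $h$, almost surely of at most linear growth in $x$ uniformly in $t$, such that for $t>0$ the function $h-W$ is $C^{1,2}$ and $\partial_t(h-W)=\Delta h+\eps^{1/2}F(\partial_xh)$.

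\begin{theorem}\label{thm:main}
Let $\D\in\{\mathbb T,\R\}$ and let $F$ satisfy~\eqref{eq:holder}. There are constants $C_\eps$, depending only on $F,\rho,\D$ and satisfying $\eps C_\eps\to c_0(F)$, with the following property. For $T>0$ let $h^\eps$ be any solution to~\eqref{eq:h} on $[0,T\eps^{-2}]$, and set
\[
H^\eps(t,x)=\eps^{1/2}h^\eps\big(t\eps^{-2},(x-\eps^{-1/2}c_1(F)t)\eps^{-1}\big)-C_\eps t.
\]
Assume that $H^\eps(0)$ is independent of the noise and converges in distribution in $C(\D)$ to $H_0$, and that the variables $\sup_x|H^\eps(0,x)|/(1+|x|)$ are tight. Then $H^\eps$ converges in distribution in $C([0,T]\times\D)$ to the Cole--Hopf solution of
\[
\partial_tH=\Delta H+c_2(F)(\partial_xH)^2+\xi,\qquad H(0)=H_0,
\]
where $\xi$ is a space-time white noise of variance $2$, independent of $H_0$.
\end{theorem}

Spaces of continuous functions carry the locally uniform topology. The Cole--Hopf solution is $c_2^{-1}\log Z$, where $\partial_tZ=\Delta Z+c_2Z\xi$ in the It\^o sense; for $c_2=0$ it is the solution of the linear equation. By differentiation, the rescaled solution $\partial_xH^\eps$ of~\eqref{eq:v} converges to the solution $u=\partial_xH$ of $\partial_tu=\Delta u+c_2(F)\partial_xu^2+\partial_x\xi$. If $u(0)$ is a white noise, then by~\cite{GP18} this is the equilibrium energy solution that appears in~\cite{GP16}.

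\begin{remark}
As in~\cite{GP16}, we assume that solutions exist, but we do not need them to be unique. For globally Lipschitz $F$, existence and uniqueness follow from the usual Picard iteration. This covers $F(u)=|u|$, for which $c_1(F)=0$ and $c_2(F)=(2\pi\sigma^2)^{-1/2}$.
\end{remark}

\begin{remark}
In~\cite{HQ18,HX19,KZ22} the noise is also mollified in time. Our proof uses that $\chi$ is white in time, and it answers the question of~\cite{HX19} for this noise only. It also uses the comparison principle, so it does not apply to the projected equation of~\cite{GP16}. We do not know if the restriction $\alpha>1/2$ is necessary.
\end{remark}

The idea is to start from the equation with quadratic nonlinearity, which the Cole--Hopf transform linearizes, and to add correctors until~\eqref{eq:h} holds up to an error that is uniformly small after rescaling. The comparison principle then traps $h^\eps$, so that we never have to estimate $\partial_xh^\eps$. This is a stochastic version of Evans' perturbed test function method~\cite{E89}. Monotonicity was used for deterministic growth models in~\cite{CS21} and to enlarge the class of initial data in~\cite{Y23}, and discrete growth models are compared with a directed polymer in~\cite{AC24}. To bound the correctors we prove a second order Boltzmann--Gibbs principle in the spirit of~\cite{GJ14,GP16}, formulated in terms of conditional expectations. These smooth out $F$, and we exploit that by martingale arguments which come from regularization by noise and stochastic sewing~\cite{D07,L20,ABLM24}.

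\paragraph{Notation}
Throughout, $\delta=\eps^{1/2}$ is small. We write $P_u$ for $e^{u\Delta}$ and for its kernel on $\R$, and $K_u=\partial_xP_u$. The white noise is extended to negative times and $(\cF_t)$ is its filtration. For an adapted field $A$ and $r\geqslant0$ we set
\[
E_rA(t,x)=\EE[A(t,x)\mid\cF_{t-r}],\qquad I_rA=A-E_rA.
\]
Since $E_rE_s=E_{r\vee s}$, a moment bound for $E_rA$ remains true when $r$ is increased. We write $A\prec b$ or $A=O(b)$ if for all $p<\infty$ and $\kappa>0$
\[
\|A(t,x)\|_p\leqslant C_{p,\kappa}\,\delta^{-\kappa}b,
\]
uniformly in $\delta$, in $(t,x)$ and in scale parameters such as $r$. Here $\|\cdot\|_p$ is the norm of $L^p(\PP)$. Such bounds can be multiplied, and they absorb powers of $\log\delta$.

\section{Preliminaries}

\paragraph{Galilean transformation}
Replacing $h(t,x)$ by $h(t,x-\delta c_1t)-\delta c_0t$ turns $F(x)$ into $F(x)-c_0-c_1x$ and shears the white noise, which does not change its law. So from now on $c_0(F)=c_1(F)=0$, and we write $\lambda=c_2(F)$.

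\paragraph{The linear equation}
Let $X(t)=\int_{-\infty}^tK_{t-s}*\chi(s)\dd s$. Denote by $\mathsf C$ the even function $\rho*\rho(-\,\cdot)$, periodized if $\D=\mathbb T$, and let $\bar{\mathsf C}=\eps/2\pi$ on the torus and $\bar{\mathsf C}=0$ on the line. Then $X$ is a stationary Gaussian field with
\[
\EE[X(t,x)X(s,y)]=\Gamma_{|t-s|}(x-y),\qquad\Gamma_u=P_u\mathsf C-\bar{\mathsf C}.
\]
Its variance is $\sigma_\eps^2=\sigma^2-\bar{\mathsf C}$. Moreover $E_rX(t)=P_rX(t-r)$, and this field has spatial covariance $\Gamma_{2r}$. In Fourier variables one sees that $|\Gamma_u|\lesssim u^{-1/2}$ and $|\Delta\Gamma_u|\lesssim u^{-3/2}$, and that
\begin{equation}\label{eq:X}
E_rX\prec1\wedge r^{-1/4},\qquad\partial_xE_rX\prec r^{-3/4},\qquad\Var(I_rX)\simeq r\wedge1.
\end{equation}
We will often use that $X(t,x)$ and $X(t,-x)$ have the same law as fields, while $K_u$ is odd. We refer to this as \emph{reflection symmetry}.

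\paragraph{The nonlinearity}
A smooth function $g$, which may depend on $\delta$ and whose derivatives grow polynomially, is called \emph{admissible} if $|g(0)|\lesssim1$ and $g$ satisfies~\eqref{eq:holder} with some $C,M$ independent of $\delta$. It has \emph{rank} $n$ if $\EE[g^{(k)}(X)]=0$ for all $k<n$.

Let $F_\delta$ be a mollification of $F$ at scale $\delta^6$. It is admissible and $|F-F_\delta|(x)\lesssim\delta^3(1+|x|)^M$. Since $|\sigma_\eps^2-\sigma^2|\leqslant\delta^2$, we have $|\EE[F_\delta^{(k)}(X)]-k!\,c_k(F)|\lesssim\delta^2$ for $k\leqslant2$. Hence
\begin{equation}\label{eq:F}
F_\delta(x)=\lambda(x^2-\sigma^2)+G(x)+\delta^2\Pi(x),
\end{equation}
where $G$ is admissible of rank $3$ and $\Pi$ is a quadratic polynomial with bounded coefficients. The functions $Q(x)=\lambda(x^2-\sigma_\eps^2)$ and $\bar F=Q+G$ are admissible of rank $2$.

\paragraph{The quadratic equation}
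Fix $t_*\in(0,1]$ and a smooth $\phi\colon\D\to\R$ whose derivatives of all positive orders are bounded. Put $t_0=-t_*\eps^{-2}$ and let $h^\circ$ be the spatially smooth solution of
\begin{equation}\label{eq:ref}
\partial_th^\circ=\Delta h^\circ+\delta\lambda\big((v^\circ)^2-\sigma^2\big)+\chi,\qquad v^\circ=\partial_xh^\circ,\qquad\delta h^\circ(t_0,x)=\phi(\eps x).
\end{equation}
For $\lambda\neq0$ it is defined through $Z=e^{\lambda\delta h^\circ}$, which solves $\mathrm dZ=\Delta Z\dd t+\lambda\delta Z\dd W$ with initial condition $\bar Z(x)=e^{\lambda\phi(\eps x)}$. We set $H^\circ(t,x)=\delta h^\circ(t\eps^{-2},x\eps^{-1})$.

We use the following standard facts about the stochastic heat equation~\cite{BC95,BG97}. They follow from the mild formulation, the Burkholder--Davis--Gundy inequality and Gronwall's lemma, together with the strict positivity of the solution~\cite{M91}.
\begin{itemize}
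\item[(S1)] Uniformly in $\eps$, $t_*$ and $s,t\in[t_0,T\eps^{-2}]$ we have $\EE[Z(t,x)]\simeq\|Z(t,x)\|_p\simeq\bar Z(x)$ and
\[
\|Z(t,x)-Z(s,y)\|_p\lesssim\delta\bar Z(x)e^{C\eps|x-y|}\big(|t-s|^{1/4}+|x-y|^{1/2}\big).
\]
\item[(S2)] Let $H^{\phi,t_*}$ be the Cole--Hopf solution started from $\phi$ at time $-t_*$ and driven by the rescaled white noise underlying $\chi$. Then $H^\circ-H^{\phi,t_*}\to0$ as $\eps\to0$. If first $t_*\to0$, and then $\phi\to H_0$ locally uniformly with a common linear bound, then $H^{\phi,t_*}$ tends to the Cole--Hopf solution started from $H_0$ at time $0$. These limits hold in probability in $C([0,T]\times\D)$.
\end{itemize}

\begin{lemma}\label{lem:ref}
Uniformly in $\eps$ and $t_*$, for $s,t\in[-t_*,T]$ and $|x-y|\leqslant1$,
\begin{equation}\label{eq:Hholder}
\|H^\circ(t,x)-H^\circ(s,y)\|_p\lesssim|t-s|^{1/4}+|x-y|^{1/2}.
\end{equation}
Moreover, for fixed $t_*$ we have $v^\circ=X+\delta w$ with $w\prec1$ on $[t_0/2,T\eps^{-2}]\times\R$.
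\end{lemma}

\begin{proof}
For $t\geqslant t_0/2$ we have $E_{t-t_0}X\prec\delta$ by~\eqref{eq:X}. If $\lambda=0$, then $v^\circ=X-E_{t-t_0}X+\delta P_{t-t_0}[\phi'(\eps\,\cdot)]$ and~\eqref{eq:Hholder} is the usual Gaussian bound. So let $\lambda\ne0$.

We first show that $\|1/Z(t,x)\|_p\lesssim1/\bar Z(x)$, by an argument taken from~\cite{PV18}. Let $(N_i)$ be the coordinates of the white noise in an orthonormal basis, and let $Z_n=\EE[Z(t,x)\mid N_1,\dots,N_n]/\EE[Z(t,x)]$. By the Feynman--Kac formula, $Z_n$ is a mixture of exponentials of affine functions of $N_1,\dots,N_n$, so $\log Z_n$ is convex. Ehrhard's inequality~\cite{E83} then says that $s\mapsto\Phi^{-1}(\PP(\log Z_n\leqslant s))$ is concave, where $\Phi$ is the normal distribution function. By (S1) and the Paley--Zygmund and Markov inequalities, there is a uniform $\gamma>0$ with $\PP(Z_n\leqslant1/2)\leqslant1-2\gamma$ and $\PP(Z_n\leqslant1/\gamma)\geqslant1-\gamma$. Concavity now gives a uniform Gaussian bound for the lower tail of $\log Z_n$, and Fatou's lemma yields the negative moments. Together with (S1) they imply~\eqref{eq:Hholder}.

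Differentiating the mild equation, we get
\[
(Zv^\circ)(t,x)=O(\delta\bar Z(x))+\int_{t_0}^t\int K_{t-s}(x-y)Z(s,y)\,W(\mathrm ds,y)\dd y.
\]
Cut $[t_0,t]$ at the points $t-2^j$, $j\geqslant0$. Consider one of the resulting intervals, with left endpoint $t-r$, and split
\[
Z(s,y)=Z(t-r,x)+[Z(s,x)-Z(t-r,x)]+[Z(s,y)-Z(s,x)].
\]
The contribution $X'$ of this interval to $X(t,x)$ is $O(r^{-1/4})$. By (S1), the first term therefore contributes $Z(t,x)X'+O(\delta\bar Z(x))$. The second one is $O(\delta r^{1/4}\bar Z(x))$ and is integrated against a martingale with deterministic bracket $\lesssim r^{-1/2}$, so it contributes $O(\delta\bar Z(x))$. For the third one let $k_u(y)=|y|^{1/2}e^{C\eps|y|}|K_u(y)|$. The squared $L^p$ norm of its contribution is at most a constant times
\[
\delta^2\bar Z(x)^2\int\!\!\iint|\mathsf C(y-y')|k_u(y)k_u(y')\dd y\dd y'\dd u\lesssim\delta^2\bar Z(x)^2\int(u^{-1/2}\wedge u^{-1})\dd u\lesssim\delta^2\bar Z(x)^2,
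\]
where $t-u$ runs through the interval. There are logarithmically many intervals, so $Zv^\circ=Z(X-E_{t-t_0}X)+O(\delta\bar Z)$. It remains to divide by $Z$.
\end{proof}

The fields constructed below involve $w$ only up to a bounded multiple of $\delta^{-3}\ll|t_0|$ into the past. So all estimates hold on $[t_0/4,T\eps^{-2}]\times\R$, and we no longer mention the time range. Implicit constants may depend on $\phi,t_*,T$. A deterministic number which may depend on $\eps$, but not on $\phi,t_*,T$, will be called \emph{intrinsic}.

\section{Boltzmann--Gibbs principle}

The rescaling multiplies $F$ by $\delta^{-2}$, so we have to control averages of the nonlinearity up to errors much smaller than $\delta^2$. Fix a smooth nonincreasing function $\omega$ with $\omega=1$ on $[0,1]$ and $\omega=0$ on $[2,\infty)$, and define
\[
\cP_Lf(t)=\int_0^\infty\omega(u/L)P_uf(t-u)\dd u,\qquad\cA_Lf(t)=-\frac1L\int_0^\infty\omega'(u/L)P_uf(t-u)\dd u,
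\]
as well as $\cK_L=\partial_x\cP_L$. Then $\cK_L$ annihilates constants, and
\begin{equation}\label{eq:PKA}
(\partial_t-\Delta)\cP_Lf=f-\cA_Lf,\qquad I_r\cK_Lf=I_r\cK_rf\quad(r\leqslant L).
\end{equation}
For $p\geqslant2$ we write $\|f\|=\sup_{t,x}\|f(t,x)\|_p$ and
\[
S_L(f)=\sum_{j\geqslant0}(1+j)(2^{-j}L)^{1/2}\|E_{2^{-j}L}f\|.
\]

\begin{lemma}\label{lem:avg}
Let $f$ be adapted with $\|f\|<\infty$, and let $k$ be a deterministic kernel with $\|k_u\|_{L^1}\lesssim u^{-1/2}\mathbf 1_{0<u\leqslant2L}$. Then the space-time convolution satisfies $\|k*f\|\lesssim S_L(f)$. In particular
\[
\|\cK_Lf\|+L^{1/2}\|\cA_Lf\|+L^{-1/2}\|\cP_Lf\|\lesssim S_L(f),\qquad\|I_r\cK_Lf\|\lesssim S_r(f)\quad(r\leqslant L).
\]
\end{lemma}

\begin{proof}
Consider the lags $u\in[r,2r]$, where $r=2^{-i}L$, and write $f=E_rf+\sum_s(E_{s/2}-E_s)f$, with $s\in\{r,r/2,\dots\}$. The first term contributes at most $Cr^{1/2}\|E_rf\|$. For the term with index $s$, divide the time interval into $r/s$ blocks of length $s$. The integrals over the even blocks form a martingale difference sequence, and so do those over the odd blocks. Each has norm $\lesssim sr^{-1/2}\|E_{s/2}f\|$, so by Burkholder's inequality their sum has norm $\lesssim s^{1/2}\|E_{s/2}f\|$. Now sum over $s$ and $i\geqslant0$.
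\end{proof}

\subsection{Gaussian computations}

\begin{lemma}\label{lem:rank}
Let $g_1,\dots,g_d$ be admissible of ranks $n_i$, let $0\leqslant k_i\leqslant n_i$ and $m=\sum_i(n_i-k_i)$. Let $(N_i)$ be a centered Gaussian vector whose covariance $\Sigma$ satisfies $|\Sigma|+|\Sigma^{-1}|\lesssim1$. Then for $a\in\R^d$
\[
\Big|\EE\prod_ig_i^{(k_i)}(a_i+N_i)\Big|\lesssim\big(|a|+|\Sigma-\sigma_\eps^2\mathrm{Id}|^{1/2}\big)^m(1+|a|)^C.
\]
\end{lemma}

\begin{proof}
Call the expectation $\Psi(a,\Sigma)$. All derivatives can be moved onto the Gaussian density, so every derivative of $\Psi$ is polynomially bounded in $a$, uniformly in $\delta$. A derivative in $\Sigma$ acts as a second derivative in $a$. At $(0,\sigma_\eps^2\mathrm{Id})$ the expectation factorizes, so there all derivatives in $a$ of order less than $m$ vanish. Hence $s\mapsto\Psi(sa,\sigma_\eps^2\mathrm{Id}+s^2(\Sigma-\sigma_\eps^2\mathrm{Id}))$ vanishes to order $m$ at $0$, and the claim is Taylor's formula.
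\end{proof}

For admissible $g$, let $g_r$ be its convolution with the law of $I_rX$. Then $E_rg^{(k)}(X)=g_r^{(k)}(E_rX)$. From~\eqref{eq:holder}, \eqref{eq:X} and Lemma~\ref{lem:rank} we obtain
\begin{align}
|g_r^{(k)}(x)|&\lesssim r^{(\alpha-k)/2}(1+|x|)^C&&\text{for }r\leqslant1,\ k\geqslant1,\label{eq:small}\\
E_rg^{(k)}(X)&\prec r^{-(n-k)/4}&&\text{for }r\geqslant1/2,\text{ if $g$ has rank }n\geqslant k.\label{eq:large}
\end{align}
Now set
\[
L_0=\delta^{-3},\qquad Y=\cK_{L_0}Q(X),\qquad q=\cK_{L_0}G(X).
\]
By~\eqref{eq:large} we have $S_{L_0}(Q(X))+S_{L_0}(G(X))\prec1$. So $Y,q\prec1$ by Lemma~\ref{lem:avg}, also if the kernel is restricted to a set of lags. For $G$ we gain more by averaging in space as well. Malliavin calculus is used for related bounds in~\cite{FG19,KWX24}.

\begin{lemma}\label{lem:G}
We have $\cA_{L_0}G(X)\prec\delta^{9/4}$. For $1/2\leqslant r\leqslant L_0$ the contribution of the lags $u\geqslant r$ to $q$ is $O(r^{-1/4})$, and $q-\cK_rG(X)\prec r^{-1/4}$.
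\end{lemma}

\begin{proof}
By a dyadic decomposition it suffices to show that $k*G(X)\prec r^{-3/4}$ whenever $1/2\leqslant r\leqslant2L_0$ and $|k_u|\lesssim r^{-1}P_{4r}\mathbf 1_{u\in[r,2r]}$. The Clark--Ocone formula and the Burkholder--Davis--Gundy and Minkowski inequalities give
\[
\|k*G(X)\|_p\lesssim\big\||k|*b\big\|_{L^2(\R\times\eps^{-1}\D)},\qquad b_u(y)=\|E_uG'(X)\|_p\,|K_u*\rho(y)|,
\]
where on the torus $k$ and $K$ are periodized. By~\eqref{eq:small} and~\eqref{eq:large} we have $\|b_u\|_{L^1}\prec u^{(\alpha-1)/2}$ for $u\leqslant1$, while $\|b_u\|_{L^1}\prec u^{-1}$ and $\|b_u\|_{L^2}\prec u^{-5/4}$ for $u\geqslant1/2$. Thus $\|b\mathbf 1_{u\leqslant r}\|_{L^1}\prec1$ and $\|b\mathbf 1_{u>r}\|_{L^2}\prec r^{-3/4}$. Since $\|k\|_{L^2}\lesssim r^{-3/4}$ and $\|k\|_{L^1}\lesssim1$, Young's inequality concludes the proof.
\end{proof}

The next lemma is the reason why $F$ need not be even.

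\begin{lemma}\label{lem:two}
For $1\leqslant r\leqslant L_0$ we have
\[
E_r[XY]\prec r^{-1/4},\qquad E_r[Xq],\ E_r[G'(X)Y],\ E_r[G'(X)q]\prec r^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $g,\tilde g$ be admissible of ranks $n,\tilde n\geqslant2$ with $m=n+\tilde n-2\leqslant3$, where $\tilde g\in\{Q,G\}$, and $\tilde n=3$ only if $\tilde g=G$. We show that
\[
E_r[g'(X)\cK_{L_0}\tilde g(X)]\prec r^{-(m-1)/4}.
\]
The four claims follow by taking $g(x)=(x^2-\sigma_\eps^2)/2$ or $g=G$, since $G$ also has rank $2$.

We work at the point $z=(t,0)$. The part of $\cK_{L_0}\tilde g(X)$ with lags $u\geqslant r/2$ is $\cF_{t-r/2}$-measurable and $O(r^{-(\tilde n-2)/4})$. As $E_{r/2}g'(X)\prec r^{-(n-1)/4}$, it satisfies the bound.

For the other lags write $X=\bar X+\tilde X$, where $\bar X=\EE[X\mid\cF_{t-r}]$, and set
\[
\Psi_{u,y}(a,b)=\EE\big[g'(a+\tilde X(z))\,\tilde g(b+\tilde X(t-u,y))\big].
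\]
By reflection symmetry $\Psi_{u,y}=\Psi_{u,-y}$, so these lags contribute
\begin{equation}\label{eq:odd}
\frac12\int_0^{r/2}\!\!\int K_u(-y)\Big[\Psi_{u,y}\big(\bar X(z),\bar X(t-u,y)\big)-\Psi_{u,y}\big(\bar X(z),\bar X(t-u,-y)\big)\Big]\dd y\dd u.
\end{equation}
By~\eqref{eq:X} all arguments are $O(r^{-1/4})$, and $\bar X(t-u,y)-\bar X(t-u,-y)\prec|y|r^{-3/4}$.

It remains to bound $\partial_b\Psi_{u,y}$. If $u\leqslant1$, we condition on $\cF_{t-u}$, which turns $g'$ into $g'_u$. Then we remove the derivative from $\tilde g'$ by Gaussian integration by parts in $\tilde X(t-u,y)$, whose variance is bounded below. With~\eqref{eq:small} this gives $|\partial_b\Psi_{u,y}|\lesssim u^{\alpha/2-1}(1+|a|+|b|)^C$. If $u\geqslant1$, the covariance matrix of $(\tilde X(z),\tilde X(t-u,y))$ is within $Cu^{-1/2}$ of $\sigma_\eps^2\mathrm{Id}$. It is uniformly nondegenerate, because $I_1X(z)$ is independent of $\cF_{t-1}$. So Lemma~\ref{lem:rank} gives $\partial_b\Psi_{u,y}\prec u^{-m/4}$ at arguments of size $O(r^{-1/4})$. Since $\int|yK_u(y)|\dd y=1$ and $m<4$, the expression~\eqref{eq:odd} is $O(r^{-3/4}r^{1-m/4})$, as claimed.
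\end{proof}

\subsection{Regularization by noise}

We call an adapted field $U$ \emph{tame} if $U\prec1$ and $I_rU\prec r^{(1+\alpha)/2}$ for $r\leqslant1$. If $g$ is admissible, $V\prec1$ and $I_rV\prec r^{1/2}$, then $I_rg(V)=I_r[g(V)-g(E_rV)]\prec r^{\alpha/2}$, and therefore
\begin{equation}\label{eq:tame}
I_r\cK_rg(V)\prec r^{(1+\alpha)/2},\qquad r\leqslant1.
\end{equation}
So $q$ is tame. Since $(\partial_t-\Delta)w=\lambda\partial_x(v^\circ)^2$, Duhamel's formula gives
\begin{equation}\label{eq:Iw}
I_rw=\lambda I_r\cK_r(v^\circ)^2.
\end{equation}
This shows first that $I_rv^\circ\prec r^{1/2}$, and then by~\eqref{eq:tame} that $w$ is tame.

Let $\Lambda(x,y)$ be smooth with polynomially growing derivatives, and let $\Lambda_s$ be its convolution in $x$ with the law of $I_sX$. Let $B$ be an adapted, possibly vector valued field with moments of all orders. We have $E_{2s}\Lambda_s(E_sX,E_{2s}B)=\Lambda_{2s}(E_{2s}X,E_{2s}B)$, so by telescoping
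\begin{equation}\label{eq:tele}
E_r\Lambda(X,B)=\Lambda_r(E_rX,E_rB)+\sum_sE_r\big[\Lambda_s(E_sX,E_sB)-\Lambda_s(E_sX,E_{2s}B)\big],
\end{equation}
where $s\in\{r/2,r/4,\dots\}$. A special case is
\begin{equation}\label{eq:prod}
E_r[g'(X)B]=E_rg'(X)\,E_rB+\sum_sE_r\big[E_sg'(X)\,E_sI_{2s}B\big].
\end{equation}

\begin{lemma}[Conditional Taylor expansion]\label{lem:taylor}
Let $g$ be admissible, $U$ tame and $r\leqslant1$.
\begin{itemize}
\item[i)] Let $B$ be adapted with $B\prec b$ and $I_sB\prec bs^\beta$ for $s\leqslant1$, where $b\leqslant\delta$ and $\beta\geqslant\alpha/2$. Then $D=g(X+\delta U+B)-g(X+\delta U)$ satisfies
\[
E_rD\prec br^{(\alpha-1)/2},\qquad E_rD-B\,E_rg'(X)\prec b\big(r^{\beta+(\alpha-1)/2}+\delta/r\big).
\]
\item[ii)] We have
\[
E_r\big[g(X+\delta U)-g(X)-\delta g'(X)U\big]-\tfrac12\delta^2U^2E_rg''(X)\prec\delta^2\big(r^{\alpha-1/2}+\delta r^{-3/2}\big).
\]
\end{itemize}
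\end{lemma}

\begin{proof}
For i), apply~\eqref{eq:tele} to $\Lambda(x,y)=g(x+\delta y_1+y_2)-g(x+\delta y_1)$ and the pair $(U,B)$. Up to polynomial weights, \eqref{eq:small} gives $|\partial_{y_2}\Lambda_s|\lesssim s^{(\alpha-1)/2}$ and $|\partial_{y_1}\Lambda_s|\lesssim\delta|y_2|s^{\alpha/2-1}$. So the term with index $s$ is
\[
O\big(bs^{\beta+(\alpha-1)/2}+\delta bs^{\alpha-1/2}\big),
\]
which is summable because $\alpha>1/2$. The leading term in~\eqref{eq:tele} is $O(br^{(\alpha-1)/2})$, and it differs from $g_r'(E_rX)E_rB$ by $O(b\delta/r)$. Replacing $E_rB$ by $B$ costs $O(br^{\beta+(\alpha-1)/2})$.

For ii), take $\Lambda(x,y)=g(x+\delta y)-g(x)-\delta g'(x)y$. Now $|\partial_y\Lambda_s|\lesssim\delta^2s^{\alpha/2-1}$ up to weights, so the sum in~\eqref{eq:tele} is $O(\delta^2r^{\alpha-1/2})$. The leading term is $\frac12\delta^2g_r''(E_rX)(E_rU)^2+O(\delta^3r^{-3/2})$, and replacing $E_rU$ by $U$ costs $O(\delta^2r^{\alpha-1/2})$.
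\end{proof}

\begin{lemma}\label{lem:R}
The field $R=w-Y\prec1$ satisfies for $r\leqslant L_0$
\begin{equation}\label{eq:IR}
I_rR=\delta I_r\cK_r(2\lambda Xw+\lambda\delta w^2)\prec\delta r^{1/2}.
\end{equation}
For $1\leqslant r\leqslant L_0$ we also have $I_rR\prec\delta(r^{1/4}+\delta^{1/2}r^{1/2})$.
\end{lemma}

\begin{proof}
The identity follows from~\eqref{eq:PKA} and~\eqref{eq:Iw}, and the first bound from $\|K_u\|_{L^1}\lesssim u^{-1/2}$. For $r\geqslant1$, \eqref{eq:prod} then gives
\[
E_r[XR]\prec r^{-1/4}+\sum_s(1\wedge s^{-1/4})(1\wedge\delta s^{1/2})\prec r^{-1/4}+\delta^{1/2}.
\]
By Lemma~\ref{lem:two} the same bound holds for $E_r[Xw]$. So $S_r(Xw)\prec r^{1/4}+\delta^{1/2}r^{1/2}$, and we conclude with Lemma~\ref{lem:avg}.
\end{proof}

\subsection{Second order terms}

The terms of order $\delta^2$ only have to be replaced by constants at some polynomial rate, and crude estimates will do. We fix
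\[
\ell=\delta^{-1/1000},\qquad\theta=\ell^{-2},\qquad c=(2\alpha-1)/4000,
\]
so that $\ell^{-1/4}\leqslant\delta^c$ and $\theta^{\alpha-1/2}\leqslant\delta^c$. A \emph{local operator} is a finite sum of expressions
\[
\Xi[A](z)=\int A(z-z_0)\prod_{i=1}^3g_i\big(E_{r_i}X(z-z_i)\big)\,\mu(\mathrm dz_0,\dots,\mathrm dz_3),\qquad z_i=(u_i,y_i).
\]
Here $r_i\in[0,\ell]$, the functions $\ell^{-2}g_i$ are admissible, and $\mu$ is a deterministic signed measure on $\{0\leqslant u_i\leqslant2\ell\}$ with $\int(1+|y_0|)\dd|\mu|\lesssim\ell$. None of these data may depend on $\phi,t_*,T$. If $g$ is admissible, $r\geqslant\theta$ and $k\leqslant2$, then $g_r^{(k)}$ is an allowed factor. Note that $\Xi[A]\prec\ell^7b$ if $A\prec b$.

Let $A$ be one of $w$, $q$, $w+q$, and correspondingly $g_A=Q$, $G$, $\bar F$. By Lemmas~\ref{lem:ref} and~\ref{lem:G} we have $(\partial_t-\Delta)A=\partial_x(g_A(X)+O(\delta))$, and so for $0<t-s\leqslant L_0$
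\begin{equation}\label{eq:duh}
A(t)=P_{t-s}A(s)+A^{[s]}(t)+O\big(\delta(t-s)^{1/2}\big),\qquad A^{[s]}(t)=\int_s^tK_{t-s'}*g_A(X(s'))\dd s'.
\end{equation}

\begin{lemma}\label{lem:mix}
Every local operator satisfies $E_{1/\delta}\Xi[1]-\EE\,\Xi[1]\prec1/\ell$. If $\EE\,\Xi[1]=0$ and $A\in\{w,q,w+q\}$, then $E_{1/\delta}\Xi[A]-a\prec1/\ell$ for an intrinsic constant $a$.
\end{lemma}

\begin{proof}
Let $\tau=\delta^{-1/8}$, $z=(t,x)$ and $r\geqslant\tau$. Deleting the noise before time $t-r$ changes each $E_{r_i}X(z-z_i)$ by $O(r^{-1/4})$. Since $\alpha>1/2$, it changes $\Xi[1](z)$ by $O(\ell^7r^{-1/8})$, and the result is independent of $\cF_{t-r}$. Hence
\begin{equation}\label{eq:mix}
E_r\Xi[1]-\EE\,\Xi[1]\prec\ell^7r^{-1/8}\leqslant\ell^7\delta^{1/64}\leqslant1/\ell.
\end{equation}
For the second claim let $\bar A=P_\tau A(t-\tau)(x)$, which is $\cF_{t-\tau}$-measurable and $O(1)$. For $u_0\leqslant2\ell$ we have $\|P_{\tau-u_0}(\cdot-y_0)-P_\tau\|_{L^1}\lesssim(1+|y_0|)\tau^{-1/2}$. So~\eqref{eq:duh} yields
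\[
\Xi[A](z)=\bar A\,\Xi[1](z)+\Xi[A^{[t-\tau]}](z)+O(\ell^7\tau^{-1/2}).
\]
By~\eqref{eq:mix}, $E_\tau$ of the first term is $O(1/\ell)$. The second term is a stationary functional of $X$ alone, and we let $a$ be its mean. Deleting the noise before time $t-1/\delta$ changes it by $O(\ell^7\tau^{1/2}\delta^{1/8})$. This error and the one in the display are both $O(\ell^7\delta^{1/16})$, which completes the proof.
\end{proof}

We can now treat the first two correction steps. Set
\begin{align*}
U&=w+q,&V_1&=v^\circ+\delta q=X+\delta U,&d_1&=F_\delta(V_1)-\lambda\big((v^\circ)^2-\sigma^2\big)-G(X),\\
L_1&=\delta^{-2-2c},&V_2&=V_1+\delta\cK_{L_1}d_1,&d_2&=F_\delta(V_2)-F_\delta(V_1).
\end{align*}

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:BG}
For $n=1,2$ and $r\leqslant1$ we have $E_rd_n\prec\delta^nr^{(\alpha-1)/2}$. There are intrinsic constants $a_1,a_2\prec\ell^7$ such that
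\begin{align}
E_r(d_1-\delta^2a_1)&\prec\delta r^{-1/2}+\delta^{2+c},&&1\leqslant r\leqslant L_0,\label{eq:BG1}\\
E_r(d_2-\delta^2a_2)&\prec\delta^{2+c},&&r\geqslant1/\delta.\label{eq:BG2}
\end{align}
\end{proposition}

\begin{proof}
By~\eqref{eq:F},
\begin{equation}\label{eq:d1}
d_1=G(X+\delta U)-G(X)+2\lambda\delta Xq+\delta^2\big[\lambda(2w+q)q+\Pi(X)\big]+O(\delta^3).
\end{equation}
Lemma~\ref{lem:taylor} i), with the tame field $0$ and $B=\delta U$, gives the bound on $E_rd_1$ for $r\leqslant1$.

Let us say that a field $J$ \emph{averages} if there is an intrinsic $a\prec\ell^7$ with $E_rJ-a\prec\delta^{-1}r^{-1/2}+\delta^c$ for $1\leqslant r\leqslant L_0$. Since $\ell^7\leqslant\delta^{-1/2}$, it is sufficient that $E_1J\prec\ell^7$ and $E_{1/\delta}J-a\prec\delta^c$. Claim~\eqref{eq:BG1} says that $\delta^{-2}d_1$ averages. We have $\delta^{-2}d_1=J_1+J_2+J_3+J_4+O(\delta)$, where
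\begin{align*}
J_1&=\delta^{-1}\big[G'(X)(Y+q)+2\lambda Xq\big],&J_2&=\lambda(2w+q)q+\Pi(X),\\
J_3&=\delta^{-2}\big[G(X+\delta U)-G(X)-\delta G'(X)U\big],&J_4&=\delta^{-1}G'(X)R.
\end{align*}

\emph{The terms $J_1$ and $J_2$.} The field $J_1$ averages by Lemma~\ref{lem:two}. By Lemma~\ref{lem:G},
\[
J_2=\lambda(2w+q)\cK_\ell G(X)+\Pi(X)+O(\ell^{-1/4}).
\]
Since $\cK_\ell G(X)$ is centered, $J_2$ averages by Lemma~\ref{lem:mix}.

\emph{The term $J_3$.} Let $\zeta_2=E_\theta G''(X)\prec\ell^2$. Lemma~\ref{lem:taylor} ii) gives $E_\theta J_3=\frac12\zeta_2U^2+O(\delta^c)$. With $\tilde U(t)=U^{[t-\ell]}(t)$ we write
\[
\zeta_2U^2=\zeta_2(U-\tilde U)^2+2\zeta_2\tilde UU-\zeta_2\tilde U^2.
\]
By~\eqref{eq:duh}, $U-\tilde U$ is within $O(\delta\ell^{1/2})$ of an $\cF_{t-\ell}$-measurable variable of size $O(1)$. As $E_\ell\zeta_2\prec\ell^{-1/4}$, the first term becomes $O(\delta^c)$ after applying $E_\ell$. The second term is a local operator applied to $U$, and $\EE[\zeta_2\tilde U]=0$ by reflection symmetry. The third is a local operator applied to $1$. So $J_3$ averages by Lemma~\ref{lem:mix}.

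\emph{The term $J_4$.} For $1\leqslant r\leqslant\ell$ we get $E_r[G'(X)R]\prec r^{-1/2}+\delta$ from~\eqref{eq:prod} and~\eqref{eq:IR}, and this suffices. So let $r\geqslant\ell$ and put $\zeta=E_\theta G'(X)\prec\theta^{(\alpha-1)/2}\leqslant\ell^{1/2}$. The same two formulas give $E_\theta[G'(X)R]=\zeta R+O(\delta\theta^{\alpha/2})$. Since $E_\ell[\zeta R]=E_\ell\zeta\,E_\ell R+E_\ell[I_\ell\zeta\,I_\ell R]$, we deduce from~\eqref{eq:IR} that
\[
E_\ell J_4=\delta^{-1}E_\ell\big[G'(X)E_\ell R\big]+E_\ell\Xi[w]+O(\delta^c),\qquad\Xi[A]=2\lambda\,(I_\ell\zeta)\,\cK_\ell(XA).
\]
The operator $\Xi$ is local and $\EE\,\Xi[1]=0$ by reflection symmetry, so $\Xi[w]$ averages. To the other term we apply~\eqref{eq:prod} with $B=E_\ell R$. Only $s>\ell/2$ contribute, so~\eqref{eq:large} and Lemma~\ref{lem:R} give
\[
E_r\big[G'(X)E_\ell R\big]\prec r^{-1/2}+\sum_{\ell/2<s<r}s^{-1/2}\,\delta\big(s^{1/4}+\delta^{1/2}s^{1/2}\big)\prec r^{-1/2}+\delta^{1+c}.
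\]
Thus $J_4$ averages, and~\eqref{eq:BG1} is proved.

\emph{The field $d_2$.} The bounds for $d_1$ imply
\begin{equation}\label{eq:S1}
S_{L_1}(d_1-\delta^2a_1)\prec\delta+\delta^{2+c}L_1^{1/2}\lesssim\delta,\qquad S_r(d_1)\prec\delta r^{\alpha/2}\quad(r\leqslant1).
\end{equation}
By Lemma~\ref{lem:avg}, the field $B_1=\delta\cK_{L_1}d_1$ thus satisfies the assumptions of Lemma~\ref{lem:taylor} i) with $b=\delta^2$ and $\beta=\alpha/2$. This gives the bound on $E_rd_2$ for $r\leqslant1$. As $F_\delta'-\bar F'=\delta^2\Pi'$, it also gives $E_\theta d_2=\bar\zeta B_1+O(\delta^{2+c})$, where $\bar\zeta=E_\theta\bar F'(X)$. Since $E_\ell\bar\zeta\prec\ell^{-1/4}$, we obtain with~\eqref{eq:PKA}
\begin{equation}\label{eq:d2}
E_\ell d_2=\delta E_\ell\big[(I_\ell\bar\zeta)\,\cK_\ell d_1\big]+O(\delta^{2+c}).
\end{equation}
Now we write~\eqref{eq:d1} as
\[
d_1=\delta(\zeta U+2\lambda Xq+e)+O(\delta^2),\qquad e=\delta^{-1}\big(G(X+\delta U)-G(X)\big)-\zeta U.
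\]
Lemma~\ref{lem:taylor} i), with $B=\delta U$ and $\beta=(1+\alpha)/2$, shows that $E_re\prec r^{(\alpha-1)/2}$ for $r\leqslant\theta$ and $E_\theta e\prec\theta^\alpha$. Therefore $\cK_\ell e\prec\theta^{\alpha/2}+\ell^{1/2}\theta^\alpha\lesssim\theta^{\alpha/2}$. Since $\bar\zeta\prec\theta^{(\alpha-1)/2}$, the contribution of $e$ to~\eqref{eq:d2} is $O(\delta^2\theta^{\alpha-1/2})$. We arrive at
\[
\delta^{-2}E_\ell d_2=E_\ell\big[(I_\ell\bar\zeta)\,\cK_\ell(\zeta U)+2\lambda(I_\ell\bar\zeta)\,\cK_\ell(Xq)\big]+O(\delta^c).
\]
In the bracket are local operators applied to $U$ and to $q$. Both satisfy $\EE\,\Xi[1]=0$ by reflection symmetry, so~\eqref{eq:BG2} follows from Lemma~\ref{lem:mix}.
\end{proof}

\section{The invariance principle}

We first turn $h^\circ$ into an approximate solution of~\eqref{eq:h}. Then we compare it with $h^\eps$, and finally we remove the parameters $\phi$ and $t_*$.

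\paragraph{Correctors}
Let $d_0=G(X)$, $L_2=\delta^{-3/2}$, $L_3=L_4=1$ and $a_0=a_3=a_4=0$. For $n=2,3,4$ we continue the iteration by
\[
B_n=\delta\cK_{L_n}d_n,\qquad V_{n+1}=V_n+B_n,\qquad d_{n+1}=F_\delta(V_{n+1})-F_\delta(V_n),
\]
so that
\begin{equation}\label{eq:sum}
d_0+\dots+d_n=F_\delta(V_n)-\lambda\big((v^\circ)^2-\sigma^2\big),\qquad n\geqslant1.
\end{equation}
We define
\[
C_\eps=a_1+a_2,\qquad\psi=\sum_{n=0}^4\cP_{L_n}(d_n-\delta^2a_n),\qquad\hat h=h^\circ+\delta\psi+\delta^3C_\eps t.
\]
Then $\partial_x\hat h=V_5$. The constant $C_\eps$ is intrinsic and $\eps C_\eps\to0$. Undoing the Galilean transformation adds $c_0(F)/\eps$ to it.

\begin{lemma}\label{lem:approx}
The function $\hat h-W$ is $C^{1,2}$, and
\[
\partial_t\hat h=\Delta\hat h+\delta F(\partial_x\hat h)+\chi-\delta\mathfrak r
\]
for a field $\mathfrak r$. For every $\kappa>0$, with probability tending to $1$,
\begin{equation}\label{eq:unif}
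\delta^{3/2}|\psi|+|V_5|+\delta^{-2-c}|\mathfrak r|\leqslant(\delta^{-1}+\eps|x|)^\kappa\qquad\text{on }[0,T\eps^{-2}]\times\R.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:ref}, \eqref{eq:PKA} and~\eqref{eq:sum}, the equation holds with
\[
\mathfrak r=(F-F_\delta)(V_5)+d_5+\sum_{n=0}^4\cA_{L_n}(d_n-\delta^2a_n).
\]
We start with moment bounds. Write $V_n=X+\delta U_n$. By~\eqref{eq:Iw} and~\eqref{eq:sum} we have $I_rU_{n+1}=I_r\cK_rF_\delta(V_n)$ for $r\leqslant1$. So by~\eqref{eq:tame}, $U_{n+1}$ is tame as soon as $U_n$ is tame and $B_n\prec\delta$. In particular $U_2$ is tame.

Proposition~\ref{prop:BG} gives
\[
S_{L_2}(d_2-\delta^2a_2)\prec\ell^7\delta^{3/2}+\delta^{2+c}L_2^{1/2}\lesssim\delta^{5/4+c},\qquad S_r(d_2)\prec\delta^2r^{\alpha/2}\quad(r\leqslant1).
\]
Hence the bounds
\[
B_n\prec\delta^{n+1/4},\qquad I_rB_n\prec\delta^{n+1/4}r^{\alpha/2}\quad(r\leqslant1)
\]
hold for $n=2$. If they hold for $n\in\{2,3\}$, then Lemma~\ref{lem:taylor} i) yields $S_r(d_{n+1})\prec\delta^{n+1/4}r^{\alpha/2}$ for $r\leqslant1$, so by Lemma~\ref{lem:avg} they hold for $n+1$. Thus $V_5\prec1$, and by H\"older continuity
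\[
d_5\prec\delta^{17\alpha/4}\leqslant\delta^{17/8},\qquad(F-F_\delta)(V_5)\prec\delta^3.
\]
By Lemma~\ref{lem:G}, \eqref{eq:S1} and the bounds just obtained, the five averages in $\mathfrak r$ are of order $\delta^{9/4}$, $\delta^{2+c}$, $\delta^{2+c}$, $\delta^{9/4}$ and $\delta^{13/4}$. So $\mathfrak r\prec\delta^{2+c}$. Also $S_{L_n}(d_n-\delta^2a_n)\prec1$ for all $n\leqslant4$, so $\psi\prec L_0^{1/2}=\delta^{-3/2}$.

Next, each of the fields $A=d_n,\psi,V_5,\mathfrak r$ satisfies a crude bound
\[
\|A(z)-A(z')\|_p\lesssim\delta^{-C}|z-z'|^\beta,\qquad|z-z'|\leqslant1,
\]
with $C,\beta>0$ independent of $p$. Indeed, this holds for $X$ and, by Duhamel's formula, for $w$. It is preserved by sums, by our convolution operators, and by composition with functions satisfying~\eqref{eq:holder}. In particular the $d_n$ are almost surely locally H\"older continuous and of polynomial growth, so $\psi\in C^{1,2}$ by Schauder's estimates.

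Now interpolate between the moment bounds and the crude bound, giving the latter an arbitrarily small weight, and apply Kolmogorov's criterion with large $p$. This shows that the supremum of the left hand side of~\eqref{eq:unif} over any unit box is $O(1)$. Markov's inequality with a high moment and a union bound over the boxes give~\eqref{eq:unif}.
\end{proof}

\paragraph{Comparison}
Let $\langle x\rangle=1+|x|$ on the line and $\langle x\rangle=1$ on the torus. Applying Kolmogorov's criterion to~\eqref{eq:Hholder} on unit intervals and summing, we see that $H^\circ$ almost surely has at most linear growth and that, uniformly in $\eps$,
\begin{equation}\label{eq:start}
\Big\|\sup_x\frac{|H^\circ(0,x)-\phi(x)|}{\langle x\rangle}\Big\|_2\lesssim t_*^{1/5}.
\end{equation}

\begin{lemma}\label{lem:comp}
Let $\eta>0$ and let $\mathcal C\subset\D$ be compact. With probability tending to $1$ the following implication holds: if $H^\eps(0,x)\leqslant H^\circ(0,x)-\eta\langle x\rangle$ for all $x$, then $H^\eps\leqslant H^\circ+\delta^{c/4}$ on $[0,T]\times\mathcal C$. The same is true with $H^\eps$ and $H^\circ$ exchanged.
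\end{lemma}

\begin{proof}
We work on the event~\eqref{eq:unif} with $\kappa=c/(20(M+1))$, and we evaluate $\psi,V_5,\mathfrak r$ at $(t\eps^{-2},x\eps^{-1})$. The function $D=H^\eps-H^\circ-\delta^2\psi$ is the rescaling of $h^\eps-\hat h$. It has at most linear growth, it is $C^{1,2}$ for $t>0$, and
\[
\partial_tD=\Delta D+\delta^{-2}\big[F(V_5+\delta\partial_xD)-F(V_5)\big]+\delta^{-2}\mathfrak r.
\]
For small $\delta$ we have $\delta^2|\psi|\leqslant\delta^{1/4}\langle x\rangle$, so the hypothesis implies $D(0)\leqslant0$. Consider the barrier
\[
\Theta(t,x)=\delta^{c/2}(1+t)\,m(x)^{1+\kappa},\qquad m(x)=(1+\delta^{16}x^2)^{1/2}.
\]
It satisfies $|\partial_x\Theta|\lesssim\delta^8m^\kappa$ and $|\Delta\Theta|\lesssim\delta^{16}$, and we have $\delta^{-1}+|x|\leqslant2\delta^{-8}m$. So~\eqref{eq:holder} and~\eqref{eq:unif} give
\[
|\Delta\Theta|+\delta^{-2}\big|F(V_5\pm\delta\partial_x\Theta)-F(V_5)\big|+\delta^{-2}|\mathfrak r|\lesssim\big(\delta^{2-8\kappa M}+\delta^{c-8\kappa}\big)m.
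\]
For small $\delta$ the left hand side is therefore strictly less than $\partial_t\Theta=\delta^{c/2}m^{1+\kappa}$.

Suppose that $D\geqslant\Theta$ somewhere in $[0,T]\times\R$. Since $\Theta$ grows superlinearly and $D(0)<\Theta(0)$, there are a first time $t>0$ and a point $x$ with $D(t,x)=\Theta(t,x)$. At this point $\partial_tD\geqslant\partial_t\Theta$, $\partial_xD=\partial_x\Theta$ and $\Delta D\leqslant\Delta\Theta$, which contradicts the strict inequality. Hence $D<\Theta$, and the first claim follows. For the second one, apply the same argument to $-D$.
\end{proof}

\paragraph{Convergence}
It remains to choose $\phi$ and $t_*$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We pass to subsequences, apply Skorokhod's representation to the initial conditions together with their weighted suprema, and condition on them. In this way we may assume that $H^\eps(0)$ is deterministic, converges locally uniformly to $H_0$, and satisfies $|H^\eps(0,x)|\leqslant C_0\langle x\rangle$. Let $H$ be the Cole--Hopf solution started from $H_0$ and driven by the rescaled white noise underlying $\chi$. Its law does not depend on $\eps$, so it suffices to show that $H^\eps-H\to0$ in probability, uniformly on $[0,T]\times\mathcal C$ for compact $\mathcal C$.

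For $\eta\in(0,1)$ choose a smooth $\phi=\phi_\eta$ with bounded derivatives such that
\[
\phi_\eta(x)\geqslant H^\eps(0,x)+2\eta\langle x\rangle\qquad\text{for all $x$ and all small $\eps$},
\]
and such that $\phi_\eta\to H_0$ locally uniformly as $\eta\to0$, with a common linear bound. On the torus we can take a smooth approximation of $H_0+3\eta$. On the line we interpolate between a smooth approximation of $H_0+3\eta\langle x\rangle$ for $|x|\leqslant1/\eta$ and $(C_0+3)\langle x\rangle$ for $|x|\geqslant1+1/\eta$.

By~\eqref{eq:start}, the hypothesis of Lemma~\ref{lem:comp} fails with probability at most $C_\eta t_*^{1/5}$. With (S2) we get for every $\gamma>0$
\[
\limsup_{\eps\to0}\PP\Big(\sup_{[0,T]\times\mathcal C}(H^\eps-H)>2\gamma\Big)\leqslant C_\eta t_*^{1/5}+\PP\Big(\sup_{[0,T]\times\mathcal C}|H^{\phi_\eta,t_*}-H|>\gamma\Big).
\]
The left hand side does not depend on $\eta$ or $t_*$, because $C_\eps$ is intrinsic. By (S2) the right hand side vanishes if we send first $t_*$ and then $\eta$ to $0$. The bound for $H-H^\eps$ follows in the same way, with $\phi_\eta$ below the initial conditions.
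\end{proof}

\end{document}
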